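\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\ov}{\overline}
\newcommand{\les}{\lessapprox}
\newcommand{\Mt}{M_{\mathrm{top}}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[]{The Riemann zeta function is nonzero at more than half of the zeros of a trigonometric polynomial}
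\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be any trigonometric polynomial, real-rooted or not. We prove that the proportion of zeros $\ga$ of $P$ with $\zeta(\frac12+i\ga)=0$ is at most $\frac12-c$, where $c>0$ is an absolute constant. This improves the bound $\frac23$ of Li and Radziwi\l\l\ for arithmetic progressions and of Gon\c calves, Kerr, Klurman and Vedana for real-rooted $P$. The proof is unconditional, and for arithmetic progressions it also improves the bound $\frac12$ that was known under the Riemann hypothesis. The main new idea is to perturb the two-piece mollifier by a bounded function of a short sum over primes.
\end{abstract}

\maketitle

\section{Introduction}

The ordinates of the zeros of $\zeta(s)$ are believed to have no additive structure. In particular, an arithmetic progression should contain only finitely many of them. Improving on Martin and Ng \cite{MN}, Li and Radziwi\l\l\ \cite{LR} showed that
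\begin{equation}\label{eq:LR}
 \limsup_{N\to\infty}\frac{\#\{n\in\Z\cap[N,2N]:\zeta(\frac12+i(an+b))=0\}}{N}\leq\frac23
\end{equation}
for all $a>0$ and $b\in\R$. Under the Riemann hypothesis, the work of Ford, Soundararajan and Zaharescu \cite{FSZ} gives $\frac12$ in place of $\frac23$, and it gives $0$ if a strong pair correlation conjecture is assumed as well (see \cite[Section 1.2]{LR}).

Gon\c calves, Kerr, Klurman and Vedana \cite{GKKV} recently extended \eqref{eq:LR}, with the same constant, to the zeros of any real-rooted trigonometric polynomial. Their proof uses the summation formula of Kurasov and Sarnak \cite{KS}, together with \cite{ACV}. They also suggested that the result should survive without real-rootedness.

\subsection{From two thirds to less than one half}

We consider functions
\[
 P(z)=\sum_{j=1}^{J}a_je^{2\pi i\la_jz}\qquad(a_j\in\C\setminus\{0\},\quad\la_1<\dots<\la_J),
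\]
and we always count their zeros with multiplicity. It is classical that a vertical strip of width $X\geq1$ contains $(\la_J-\la_1)X+O_P(1)$ zeros. Our main result lowers the constant in \cite[Theorem 1]{GKKV} and removes its hypothesis on the zeros.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for every trigonometric polynomial $P$ with $J\geq2$,
\[
 \limsup_{T\to\infty}\frac{\#\{\ga\in\C:T\leq\Re\ga\leq2T,\ P(\ga)=\zeta(\frac12+i\ga)=0\}}{\#\{\ga\in\C:T\leq\Re\ga\leq2T,\ P(\ga)=0\}}\leq\frac12-c.
\]
\end{theorem}

The same bound holds among the real zeros alone, whenever these have positive density.

\begin{theorem}\label{thm:real}
With the same constant $c$, every trigonometric polynomial $P$ satisfies
\[
 \#\{\ga\in[T,2T]:P(\ga)=\zeta(\tfrac12+i\ga)=0\}\leq(\tfrac12-c)\,\#\{\ga\in[T,2T]:P(\ga)=0\}+o_P(T).
\]
\end{theorem}

Applying this to a sine function and to a secular determinant, we obtain the following.

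\begin{corollary}
The constant $\frac23$ may be replaced by $\frac12-c$ in \eqref{eq:LR}, and in the bound of \cite[Corollary 3]{GKKV} for the spectrum of a compact metric graph.
\end{corollary}

The constant $c$ is effective but extremely small, and we do not compute it. The true proportion should be $0$. We are not able to prove this.

\subsection{Comments on the proofs}

Let $F=\zeta M$, where $M$ is a mollifier of length almost $T^{1/2}$. The constant $\frac23$ is the mean of $|1-\frac13F|^2$, a nonnegative function equal to $1$ at the zeros of $\zeta$. The two-piece mollifier of Michel and VanderKam \cite{MV} corresponds to the function $(1-\frac12\Re F)^2$. Its mean is $\frac12$, provided that the mean of $F^2$ is $1$. This leads to bilinear exponential sums for which the double large sieve (see \cite{FI}) just fails. We save a power of $T$ in these sums by applying Weyl differencing to operators, in the form of iterated commutators. For Kloosterman sums, Shkredov \cite{Sh} obtained a comparable saving from expansion in $\mathrm{SL}_2(\mathbb F_p)$.

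There are reasons to regard $\frac12$ as a barrier. For Dirichlet $L$-functions, \v Cech and Matom\"aki \cite{CM} proved that the two-piece mollifier is optimal in a wide class. Moreover, the half-integer model for the zeros studied by Lagarias and Rodgers \cite{LaR} and by Tao \cite{Tao} gives exactly $\frac12$ when its lattice passes through the sampling points. That model guided our argument, but it is not used in the proofs. To get past $\frac12$ we use
\[
 \bigl(1-\tfrac12\Re F-\alpha\beta\Im F\bigr)^2,
\]
where $\alpha$ is a small constant and $\beta$ is a truncation of the imaginary part of a short sum over primes. To first order in $\alpha$, this multiplies $M$ by the unimodular function $e^{-2i\alpha\beta}$. Since $\Re F\,\Im F=\frac12\Im F^2$, the term linear in $\alpha$ involves only $F$ and $F^2$. We thus avoid the mean of $|F|^2$ twisted by primes, which would require a mollifier longer than $T^{1/2}$. One range in the twisted mean of $F^2$ remains out of reach, but we show that it is small in mean square.

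As in \cite{LR,GKKV}, we compare discrete and continuous means one frequency at a time. The summation formula that we need comes from viewing the real zeros of $P$ as the times at which a linear flow on a torus meets a hypersurface. This point of view appears, for instance, in \cite{Sop}.

\section{Preliminaries}

We write $e(x)=e^{2\pi ix}$, $L=\log T$ and $s=\frac12+it$, where $T\leq t\leq2T$. The notation $X\les Y$ means $|X|\leq T^{o(1)}Y$. A \emph{Dirichlet polynomial of length $N$} is a sum $\sum_{n\leq N}a_nn^{-s}$ with $a_n\les1$. Implied constants may depend on all fixed parameters unless they are said to be absolute, and $A$ denotes an arbitrarily large constant.

\subsection{A summation formula for arbitrary trigonometric polynomials}

\begin{proposition}\label{prop:sum}
Given $P$ and $\ep_0>0$, there are $y_0>0$ and weights $\sigma_\ga\in[0,1]$, attached to the real zeros of $P$, with the following properties.
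\begin{enumerate}
\item[(a)] With at most $(\ep_0+o(1))T$ exceptions, the zeros with $T\leq\Re\ga\leq2T$ and $|\Im\ga|<y_0$ are real and have $\sigma_\ga=1$.
\item[(b)] There are numbers $c_\la$, indexed by a countable subset of $\R$ containing $0$, such that $c_0\geq0$, $\sum_{|\la|\leq R}|c_\la|\ll R^{O(1)}$ for $R\geq2$, and
\[
 \sum_\ga\sigma_\ga f(\ga)=\sum_\la c_\la\int_\R f(t)e^{i\la t}\d t\qquad(f\in C_c^\infty(\R)).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\bl\in\R^m$ with rationally independent coordinates such that $\la_j=k_j\cdot\bl$ with $k_j\in\Z^m$. Then $P(z)=\mathcal P(z\bl)$, where $\mathcal P(u)=\sum_ja_je(k_j\cdot u)$. Let $Z$ be the zero set of $\mathcal P$ in $\R^m/\Z^m$. Call $u\in Z$ \emph{regular} if, for all small $v\in\bl^\perp$, the function $z\mapsto\mathcal P(u+v+z\bl)$ has just one zero $g(v)$ in a fixed small disc about $0$, this zero has constant multiplicity, and $g$ is real-valued and analytic. The remaining points of $Z$ form a compact set $Z_0$.

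We claim that $Z_0+[-1,1]\bl$ has measure zero. Fix $u\in Z$. By the Weierstrass preparation theorem, the small zeros of $z\mapsto\mathcal P(u+v+z\bl)$ are the roots of a monic polynomial whose coefficients are analytic in $v$. Outside a closed null set of $v$, these roots are locally given by distinct analytic functions $g_i(v)$ with constant multiplicities. On a small ball, each $\Im g_i$ vanishes either identically or on a null set. So for almost every small $v$, all points $u+v+x\bl$ of $Z$ with $x$ small are regular. The claim follows by compactness.

We may therefore choose an open set $U\supset Z_0$ such that $U'=\ov U+[-1,1]\bl$ has arbitrarily small measure. Take a smooth function $0\leq\sigma\leq1$ on the torus that vanishes near $Z_0$ and equals $1$ outside $U$, and set $\sigma_\ga=\sigma(\ga\bl)$. If $(\Re\ga)\bl\in U$, then $t\bl\in U'$ whenever $|t-\Re\ga|\leq1$. The flow $t\bl$ is equidistributed and each $t$ arises from $O_P(1)$ zeros, so there are at most $(\ep_0+o(1))T$ such zeros with $T\leq\Re\ga\leq2T$. Since $Z\setminus U$ is compact and consists of regular points, there is $y_0>0$ such that $\mathcal P(u+iy\bl)\neq0$ for $u\notin U$ and $0<|y|<y_0$. This proves (a).

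For (b), let $S(u)=\sum_x\sigma(u+x\bl)f(x)$, where $x$ runs over the real zeros of $\mathcal P(u+x\bl)$. This is a smooth function on the torus. Use a partition of unity to cover $Z\cap\operatorname{supp}\sigma$ by finitely many charts $p(v)=u_0+v+g(v)\bl$. The map $(v,x)\mapsto p(v)-x\bl$ has constant Jacobian. Hence the $k$-th Fourier coefficient of $S$ is $c_\la\int f(x)e^{i\la x}\d x$, where $\la=2\pi k\cdot\bl$ and $c_\la$ is a finite sum of integrals
\[
 \int_{\bl^\perp}\sigma_1(v)\,e(-k\cdot p(v))\d v,\qquad\sigma_1\in C_c^\infty,\quad\sigma_1\geq0.
\]
Thus $c_0\geq0$ and $c_\la\ll1$. If $|k|$ exceeds a large multiple of $|\la|$, the gradient of the phase has size $\asymp|k|$, and so $c_\la\ll|k|^{-A}$. Therefore $\sum_{|\la|\leq R}|c_\la|\ll R^m$. Evaluating the Fourier series of $S$ at $0$ gives the formula.
\end{proof}

\subsection{Discrete mollified moments}

Fix weights as above, and a function $\p\in C_c^\infty((1,2))$ with $\p\geq0$ and $\int\p=1$. By (b) and dominated convergence,
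\begin{equation}\label{eq:mass}
 \sum_\ga\sigma_\ga\p(\ga/T)=(c_0+o(1))T.
\end{equation}
Suppose that $c_0>0$, and put
\[
 \E f=\frac1{c_0T}\sum_\ga\sigma_\ga\p\Bigl(\frac\ga T\Bigr)f(\ga),\qquad
 \|f\|=(\E|f|^2)^{1/2},\qquad
 I_f(\la)=\frac1T\int\p\Bigl(\frac tT\Bigr)f(t)e^{i\la t}\d t.
\]
Then
\begin{equation}\label{eq:poisson}
 \E f=\frac1{c_0}\sum_\la c_\la I_f(\la).
\end{equation}
Every $f$ to which we apply \eqref{eq:poisson} is a combination of functions $(n'/n)^{it}$ with $n,n'\leq T^4$, so integration by parts makes the terms with $|\la|>5L$ negligible. In particular, a uniform bound $I_f(\la)\ll T^{-\delta}$ with $\delta>0$ implies $\E f\ll T^{-\delta/2}$.

For a real function $q\in C_c^\infty(\R)$ we define
\[
 M_q=\sum_{h\geq1}\frac{\mu(h)}{h^s}\,q\Bigl(\frac{\log h}L\Bigr),\qquad D_q=\sum_{n\geq1}\frac1{n^s}\,q\Bigl(\frac{\log n}L\Bigr).
\]
Given $0<\ep<1/100$, choose $Q\in C_c^\infty((-1,\frac12-\ep))$ with $|Q'|\leq8$ and $Q(a)=1-2a$ for $0\leq a\leq\frac12-2\ep$. Given $0<\kappa<1/100$, set
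\[
 M=M_Q,\qquad F=\zeta(s)M,\qquad\Pi=\sum_{T^{\kappa/2}<p\leq T^\kappa}\frac1{p^s},\qquad\beta=\1_{|\Pi|\leq\kappa^{-1/2}}\Im\Pi.
\]

\begin{proposition}[The mollified moments]\label{prop:moments}
We have
\begin{equation}\label{eq:moments}
 \E F=1+o(1),\qquad\E|F|^2=1+\int_0^\infty Q'(a)^2\d a+o(1),\qquad\E F^2=1+o(1).
\end{equation}
Moreover, there is an absolute constant $\kappa$ such that, for every $\ep$ and all large $T$,
\begin{equation}\label{eq:twisted}
 \E\bigl[\beta\,\Im(F-\tfrac14F^2)\bigr]\geq\kappa/5.
\end{equation}
\end{proposition}

The theorems follow quickly. Let $G=1-\frac12\Re F$. Since $\int_0^\infty Q'^2=2+O(\ep)$ with an absolute constant,
\[
 \E G^2=\E1-\Re\E F+\tfrac18\bigl(\E|F|^2+\Re\E F^2\bigr)=\tfrac12+O(\ep)+o(1).
\]
We also have $G\Im F=\Im(F-\frac14F^2)$, and $\E(\beta\Im F)^2\leq4/\kappa$ for small $\ep$. At a zero of $\zeta$ we have $G-\alpha\beta\Im F=1$. Taking $\alpha=\kappa^2/20$, we obtain
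\[
 \E\,\1_{\zeta(s)=0}\leq\E(G-\alpha\beta\Im F)^2\leq\frac12-\frac{2\alpha\kappa}5+\frac{4\alpha^2}\kappa+O(\ep)+o(1).
\]
Letting $\ep\to0$ gives $\E\,\1_{\zeta(s)=0}\leq\frac12-c+o(1)$ with $c=\kappa^3/100$. By \eqref{eq:mass},
\[
 \sum_{\zeta(1/2+i\ga)=0}\sigma_\ga\p(\ga/T)\leq(\tfrac12-c)\sum_\ga\sigma_\ga\p(\ga/T)+o(T),
\]
and this inequality is trivial if $c_0=0$. Choose $\p$ with $\p\leq1+3\ep_0$ everywhere and $\p\geq1$ on $[1+\ep_0,2-\ep_0]$. Proposition \ref{prop:sum}(a) then gives Theorem \ref{thm:real} with an error $O_P(\ep_0T)$, and $\ep_0$ is arbitrary.

For Theorem \ref{thm:main} we must also count the nonreal common zeros. There are at most $(\ep_0+o(1))T$ with $|\Im\ga|<y_0$, by Proposition \ref{prop:sum}(a). There are $o(T)$ with $|\Im\ga|\geq y_0$, because $\zeta$ has $o(T)$ zeros up to height $2T$ at distance at least $y_0$ from the critical line \cite[Chapter 9]{Ti}.

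We prove \eqref{eq:moments} in Sections \ref{sec:first} and \ref{sec:second}, and \eqref{eq:twisted} in Section \ref{sec:twisted}.

\subsection{Three lemmas on Dirichlet polynomials}

Fix $\om_0\in C_c^\infty((-1,\frac{11}{10}))$ with $0\leq\om_0\leq1$ and $\om_0=1$ on $[0,\frac{21}{20}]$. A standard contour shift gives $\zeta(s)=D_{\om_0}+O(T^{-A})$, and from now on we identify the two. Put $\chi(t)=e^{i\pi/4}(2\pi e/t)^{it}$.

\begin{lemma}\label{lem:flip}
Let $w$ be smooth and supported in $[\frac12,T^2]$, with $y^jw^{(j)}(y)\ll_j1$. Then
\[
 \sum_n\frac{w(n)}{n^s}=\chi(t)\sum_n\frac{w(t/2\pi n)}{n^{\bar s}}+O(T^{-4/5}),
\]
and both sums are $O(T^{1/5})$.
\end{lemma}

\begin{proof}
The Mellin transform of $w$ satisfies $\tilde w(iv)\ll L(1+|v|)^{-A}$. Up to $O(T^{-A})$, the two sums equal
\[
 \frac1{2\pi}\int\tilde w(iv)\zeta(s+iv)\d v\qquad\text{and}\qquad\frac1{2\pi}\int\tilde w(iv)\Bigl(\frac t{2\pi}\Bigr)^{-iv}\zeta(\bar s-iv)\d v.
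\]
For $|v|\leq T^{1/100}$, the functional equation and Stirling's formula give
\[
 \zeta(s+iv)=\chi(t)(t/2\pi)^{-iv}\zeta(\bar s-iv)\bigl(1+O((1+v^2)/T)\bigr).
\]
The lemma now follows from the bound $\zeta(s+iv)\les T^{1/6}$.
\end{proof}

The next lemma isolates the spacing argument of \cite{LR,GKKV}.

\begin{lemma}\label{lem:diag}
Fix $0<\delta<\frac12$, and let
\[
 f(t)=\sum_{\substack{(r,r')=1\\rr'\leq T^{2-\delta}}}\frac{C(r,r')}{\sqrt{rr'}}\Bigl(\frac{r'}r\Bigr)^{it},
\]
where $C$ may depend on $t$ subject to $\partial_t^jC\les T^{-j}$ for $j\geq0$. Suppose that, uniformly in $t$, we have $C(1,1)=C_0+o(1)$ with $C_0\ll1$ independent of $t$, and
\[
 C(r,r')\ll(rr')^{1/4}/L\qquad(1<rr'\leq T^\delta).
\]
Then $\E f=C_0+o(1)$.
\end{lemma}

\begin{proof}
A pair $(r,r')$ contributes negligibly to $I_f(\la)$ unless $|\log(r/r')-\la|\leq T^{-1+\delta/4}$. The logarithms of distinct fractions with $rr'\leq X$ are $\gg1/X$ apart, so $O(1+XT^{-1+\delta/4})$ such pairs have $rr'\asymp X$. Hence those with $rr'>T^\delta$ contribute $\les T^{-\delta/4}$. At most one such pair has $rr'\leq T^\delta$, and it satisfies $rr'\gg e^{|\la|}$. Therefore
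\[
 I_f(\la)=\1_{\la=0}(C_0+o(1))+O\bigl(\1_{0<|\la|\leq T^{-1/2}}+e^{-|\la|/4}/L+T^{-\delta/5}\bigr).
\]
We insert this in \eqref{eq:poisson}, noting that $\sum_{0<|\la|\leq T^{-1/2}}|c_\la|\to0$.
\end{proof}

For real $W,W^*\in C_c^\infty(\R^2)$ and coprime $r,r'$, put
\begin{gather*}
 a_W(n)=\sum_{hm=n}\mu(h)W\Bigl(\frac{\log h}L,\frac{\log m}L\Bigr),\qquad
 \D_{W,W^*}(r,r')=\sum_{d\geq1}\frac{a_W(rd)a_{W^*}(r'd)}d,\\
 \langle W,W^*\rangle=W(0,0)W^*(0,0)+\int_0^\infty\!\!\int_0^\infty(\partial_a-\partial_b)W\cdot(\partial_a-\partial_b)W^*\d a\d b.
\end{gather*}
Let $W_{h,m}$ be the translate $W(a+\frac{\log h}L,b+\frac{\log m}L)$, and let $\tau$ be the divisor function. Part (a) below is a variant of \cite[Lemma 1]{LR}. We prove it by the Fourier-analytic treatment of sieve weights found in \cite{Pol}.

\begin{lemma}\label{lem:euler}
The following hold uniformly for $W,W^*$ in a bounded subset of $C_c^\infty(\R^2)$.
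\begin{enumerate}
\item[(a)] If a prime $p$ divides $rr'$, then $\D_{W,W^*}(r,r')\ll\tau(rr')^3(\log p)/L$.
\item[(b)] If each of $r,r'$ is a product of zero, one or two primes exceeding $T^{\kappa/2}$, then
\[
 \D_{W,W^*}(r,r')=\sum_{hm=r}\ \sum_{h'm'=r'}\mu(h)\mu(h')\langle W_{h,m},W^*_{h',m'}\rangle+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W(a,b)=\iint\widehat W(\xi_1,\xi_2)e^{-(1+i\xi_1)a-(1+i\xi_2)b}\d\xi_1\d\xi_2$ with $\widehat W$ a Schwartz function. Do the same for $W^*$, with variables $\xi_3,\xi_4$. Put $z_j=(1+i\xi_j)/L$ and $\Xi=2+\sum|\xi_j|$. Then $\D_{W,W^*}(r,r')$ is the integral of $\widehat W\,\widehat{W^*}$ against
\begin{equation}\label{eq:eulerprod}
 \sum_{d\geq1}\frac{f(rd)f^*(r'd)}d,\qquad\text{where }f(n)=\sum_{hm=n}\frac{\mu(h)}{h^{z_1}m^{z_2}}
\end{equation}
and $f^*$ is defined likewise with $z_3,z_4$. These functions are multiplicative, and for $j\geq1$
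\[
 |f(p^j)|\leq|p^{-z_2}-p^{-z_1}|\leq\min(2p^{-1/L},\ \Xi(\log p)/L).
\]
Splitting the primes at $\log p=L/\Xi$, we see that the Euler factors of \eqref{eq:eulerprod} at $p\nmid rr'$ have product $O(\Xi^4)$. The factor at a prime $p\mid rr'$ is at most $\min(6,3\Xi(\log p)/L)$ in modulus. This proves (a).

In case (b), for $\xi$ in a bounded set, \eqref{eq:eulerprod} equals
\begin{align*}
 &(f(r)f^*(r')+o(1))\frac{\zeta(1+z_1+z_3)\zeta(1+z_2+z_4)}{\zeta(1+z_1+z_4)\zeta(1+z_2+z_3)}\\
 &\hspace{3cm}=f(r)f^*(r')\Bigl(1+\frac{(z_1-z_2)(z_3-z_4)}{(z_1+z_3)(z_2+z_4)}\Bigr)+o(1).
\end{align*}
The last bracket integrates against $\widehat W\,\widehat{W^*}$ to $\langle W,W^*\rangle$, and multiplying $\widehat W$ by $h^{-z_1}m^{-z_2}$ replaces $W$ by $W_{h,m}$. Dominated convergence gives (b).
\end{proof}

\section{The first moment}\label{sec:first}

The Dirichlet polynomial $F$ has length $T^{8/5}$. Let $\Lambda$ be the von Mangoldt function. For $n\leq T^{1/4}$, the $n$-th coefficients of $F$ and $F^2$ are
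\begin{equation}\label{eq:coeffs}
 \1_{n=1}+\frac{2\Lambda(n)}L\qquad\text{and}\qquad\1_{n=1}+\frac{4\Lambda(n)}L+\frac{4(\Lambda*\Lambda)(n)}{L^2}.
\end{equation}
The first moment and its twist by $\Pi$ are covered by the following lemma.

\begin{lemma}\label{lem:first}
Let $j\in\{1,2\}$ and $\delta>0$. Let $Z$ be a Dirichlet polynomial of length $T^{2-\delta}$ whose coefficients agree with those of $F^j$ up to $T^{1/4}$. Then $\E Z=1+o(1)$. If $\delta>\kappa$, then also
\[
 \E[Z\Pi]=o(1)\qquad\text{and}\qquad\E[Z\ov\Pi]=j\kappa+o(1).
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:diag} with a sufficiently small exponent. Let $z(n)$ be the coefficients of $Z$. The first claim follows from $z(n)\ll(\log n)/L$ for $1<n\leq T^{1/4}$. The product $Z\Pi$ has no terms with $rr'\leq T^{\kappa/4}$. In $Z\ov\Pi$ such terms have $r'=1$, and $C(r,1)=\sum_pz(pr)/p$, with $p$ running over the primes in $\Pi$. By \eqref{eq:coeffs} this is $O((\log r)/L)$ for $r>1$, while
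\[
 C(1,1)=\frac{2j}L\sum_{T^{\kappa/2}<p\leq T^\kappa}\frac{\log p}p=j\kappa+o(1).\qedhere
\]
\end{proof}

In particular $\E F=1+o(1)$.

\section{The second moments}\label{sec:second}

\subsection*{Step 1: The mean of \texorpdfstring{$|F|^2$}{|F|2}}

This is a smoothed version of a calculation in \cite{LR,GKKV}, and the main term is that of \cite{BCH}. Let $V(x)=\frac1{2\pi i}\int_{(1)}x^{-z}e^{z^2}\d z/z$. The approximate functional equation \cite[Lemma 4]{LR} states that
\[
 |\zeta(s)|^2=2\sum_{mn<T^{1+\ep}}\frac{(n/m)^{it}}{\sqrt{mn}}V\Bigl(\frac{2\pi mn}t\Bigr)+O(T^{-2/3}).
\]
So, up to $O(T^{-1/6})$, the function $|F|^2$ has the shape required in Lemma \ref{lem:diag} with $\delta=\ep/4$. If $b_h$ are the coefficients of $M$, then
\[
 C(r,r')=\sum_{h,h'}b_hb_{h'}\sum_{\substack{hm=rd,\ h'n=r'd\\mn<T^{1+\ep}}}\frac2dV\Bigl(\frac{2\pi mn}t\Bigr).
\]
Let $rr'\leq T^{\ep/4}$. For fixed $h,h'$, the solutions $(m,n,d)$ of the two equations are the multiples of one triple $(m_0,n_0,d_0)$, where $m_0/n_0$ is $rh'/(r'h)$ in lowest terms. Thus $m_0,n_0\leq T^{1/2-3\ep/4}$. Dropping the condition $mn<T^{1+\ep}$ and shifting the contour in $V$, we find that the inner sum is
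\begin{equation}\label{eq:inner}
 \frac1{d_0}\Bigl(\log\frac t{2\pi m_0n_0}+2\ga_0+O(T^{-\ep})\Bigr),
\end{equation}
where $\ga_0$ is Euler's constant.

Choose $\om_t$ in a bounded subset of $C_c^\infty((-1,1))$, equal to $1$ on $[0,\frac12-\frac\ep2]$, with $\int_0^\infty\om_t=\log(t/2\pi)/(2L)$. Choose $\om_\infty\in C_c^\infty(\R)$ equal to $1$ on $[0,2]$. Partial summation gives
\[
 \sum_{j\geq1}\frac1j\,\om_t\Bigl(\frac{\log jm_0}L\Bigr)\om_\infty\Bigl(\frac{\log jn_0}L\Bigr)=\frac12\log\frac t{2\pi}-\log m_0+\ga_0+O(T^{-\ep/4}).
\]
We add the same formula with $m_0,n_0$ interchanged and compare with \eqref{eq:inner}. Since $\sum_{h,h'}1/d_0\les1$, we get
\[
 C(r,r')=\D_{W,W^*}(r,r')+\D_{W^*,W}(r,r')+O(T^{-\ep/5}),
\]
where $W=Q(a)\om_t(b)$ and $W^*=Q(a)\om_\infty(b)$. Now
\[
 \langle W,W^*\rangle=1+\int_0^\infty Q'^2\int_0^\infty\om_t-\int_0^\infty QQ'\int_0^\infty\om_t'=\frac12+\frac12\int_0^\infty Q'^2+o(1).
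\]
Lemmas \ref{lem:euler} and \ref{lem:diag} give the second formula in \eqref{eq:moments}.

\subsection*{Step 2: The mean of \texorpdfstring{$F^2$}{F2}}

Here Lemma \ref{lem:diag} is not enough. A \emph{smooth block of size $N\geq1$} is a sum $\sum_nw(n/N)n^{-s}$ with $w$ in a bounded set of smooth functions supported in $[\frac12,2]$. The following estimate is proved in Section \ref{sec:off}.

\begin{proposition}\label{prop:off}
Let $\ep>0$. Let $D_1,D_2$ be smooth blocks of sizes $N_1,N_2\leq T^{3/2}$, and let $B$ and $E$ be Dirichlet polynomials of lengths $T^{1-\ep}$ and $K\leq T^{1/10}$. In each of the following cases there is $\delta>0$, depending only on the parameters $\ep$ and $\eta$, such that $I_f(\la)\ll T^{-\delta}$ uniformly for $\la\in\R$.
\begin{enumerate}
\item[(i)] $f=D_1D_2B\ov E$, and $N_1N_2\geq KT^{1+\ep}$.
\item[(ii)] $f=D_1D_2BE$ or $f=D_1D_2B\ov E$, and
\[
 \max(N_1,N_2)\geq T^{1/2+\eta},\qquad K\leq T^{\kappa_0(\eta)}.
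\]
Here $0<\eta<\frac12$, and $\kappa_0(\eta)>0$ is a suitable constant independent of $\ep$.
\end{enumerate}
\end{proposition}

Split each factor $\zeta$ in $F^2=\zeta^2M^2$ into smooth blocks, and split $M^2$ into sums $B$ over dyadic intervals $[R,2R)$, where $R\leq T^{1-2\ep}$. This gives $O(L^3)$ products $D_1D_2B$. Those with $N_1N_2R\leq T^{2-\ep}$ add up to a polynomial whose mean is $1+o(1)$, by Lemma \ref{lem:first}. The others have $N_1N_2\geq T^{1+\ep}$, so their total mean is $o(1)$ by Proposition \ref{prop:off}(i) with $E=1$. This completes the proof of \eqref{eq:moments}.

\section{The twisted moment}\label{sec:twisted}

We now prove \eqref{eq:twisted}. Let $0<\eta<1/100$ and $\kappa=\min(\eta/20,\kappa_0(\eta))$. In the displayed estimates of this section the implied constants are \emph{absolute}, and $T$ is large in terms of all the parameters.

\subsection*{Step 1: Upper bounds for mean squares}

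\begin{lemma}\label{lem:norm}
Let $k\in\{0,1,2\}$. Let $q,\om\in C_c^\infty(\R)$ be real and supported in $(-\infty,a_0]$ and $(-\infty,b_0]$, where $a_0+b_0+k\kappa<1$. Then
\[
 \|D_\om M_q\Pi^k\|^2\ll\|q\|_\infty^2\|\om\|_\infty^2+\|q'\|_2^2\|\om\|_2^2+\|q\|_2^2\|\om'\|_2^2+o(1),
\]
uniformly for $q,\om$ in bounded sets. Also $\|\Pi^4\|\ll1$.
\end{lemma}

\begin{proof}
Write $\Pi^k=\sum_u\alpha_uu^{-s}$ and $W=q(a)\om(b)$. The function $|D_\om M_q\Pi^k|^2$ has the shape required in Lemma \ref{lem:diag}. For $rr'\leq T^{\kappa/4}$ its coefficients are
\[
 C(r,r')=\sum_{u,v}\frac{\alpha_u\alpha_v}{[u,v]}\,\D_{W,W}\Bigl(\frac{rv}{(u,v)},\frac{r'u}{(u,v)}\Bigr).
\]
Since $\sum1/p\ll1$ over the primes in $\Pi$, we have $\sum_{u,v}\alpha_u\alpha_v/[u,v]\ll1$. Lemma \ref{lem:euler}(a) gives the required bound when $rr'>1$. Lemma \ref{lem:euler}(b) and the Cauchy--Schwarz inequality bound $C(1,1)$ by the stated quantity, which is invariant under translations of $q$ and $\om$. For $|\Pi^4|^2$, the only term with $rr'\leq T^{\kappa/4}$ is $C(1,1)\ll1$.
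\end{proof}

Using a smooth dyadic partition of unity in the variable $\frac12-a$, write $Q=\sum_\nu q_\nu$. Here $\nu$ runs over finitely many powers of $2$, and
\[
 \operatorname{supp}q_\nu\subset[\tfrac12-4\nu,\tfrac12-\nu],\qquad q_\nu\ll\nu,\qquad q_\nu'\ll1.
\]
Only $\nu<\frac12$ contribute to $M$.

\begin{lemma}\label{lem:piece}
Let $k\in\{0,1,2\}$, $\nu<\frac12$, and $\om\in C_c^\infty((-1,\frac{11}{10}))$ with $|\om|\leq1$. Suppose that $k=0$, or that $\nu>10\kappa$, or that $\om(b)=0$ for $|b-\frac12|\leq10\kappa$. Then
\[
 \|D_\om M_{q_\nu}\Pi^k\|^2\ll\nu^2+\nu\|\om\|_2^2+\nu^3\|\om'\|_2^2.
\]
\end{lemma}

\begin{proof}
Take a smooth function $0\leq\varrho\leq1$ with $\varrho'\ll1/\nu$, equal to $1$ for $b\leq\frac12-\frac\nu4$ and to $0$ for $b\geq\frac12+\frac\nu4$. Put $\om_-=\om\varrho$ and $\om_+=\om(1-\varrho)$. By Lemma \ref{lem:flip},
\[
 |D_{\om_+}|=|D_{\om_+(x_t-\,\cdot\,)}|+O_\om(T^{-4/5}),\qquad x_t=\log(t/2\pi)/L.
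\]
Both $\om_-$ and $\om_+(1-\cdot)$ are supported in $b\leq\frac12+\frac\nu4$. If $\nu\leq10\kappa$ and $k>0$, they are supported in $b\leq\frac12-10\kappa$. So Lemma \ref{lem:norm} applies to both, with $a_0=\frac12-\nu$. It gives the stated bound because $\|\om_\pm'\|_2^2\ll\|\om'\|_2^2+1/\nu$. Finally,
\[
 |D_{\om_+(x_t-\,\cdot\,)}-D_{\om_+(1-\,\cdot\,)}|\leq\int_{|x-1|\leq2/L}|D_{\om_+'(x-\,\cdot\,)}|\d x,
\]
and this contributes $o(1)$ by Minkowski's inequality and Lemma \ref{lem:norm}.
\end{proof}

\subsection*{Step 2: The critical range}

Let $0\leq\om_1,\om_2\leq1$ be smooth bump functions centered at $\frac12$. We take $\om_1$ equal to $1$ within distance $10\kappa$ of $\frac12$, vanishing beyond distance $20\kappa$, and with $\om_1'\ll1/\kappa$. We take $\om_2$ equal to $1$ within distance $2\eta$, vanishing beyond distance $4\eta$, and with $\om_2'\ll1/\eta$. Define
\[
 \Mt=\sum_{\nu\leq10\kappa}M_{q_\nu},\qquad F_1=D_{\om_1}\Mt,\qquad F_2=D_{\om_2}\Mt,\qquad F_0=F-F_1.
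\]
For $\nu\leq10\kappa$, the bound in Lemma \ref{lem:piece} is $O(\nu\kappa)$ when $\om=\om_1$. It is $O(\nu\eta)$ when $\om=\om_2$ or $\om=\om_2-\om_1$, and $O(\nu)$ when $\om=\om_0-\om_1$. For $\nu>10\kappa$ and $\om=\om_0$ it is $O(\nu)$. Taking square roots and summing over $\nu$, we obtain
\begin{equation}\label{eq:norms}
 \|F_1\|\ll\kappa,\qquad\|F_2\|+\|(F_2-F_1)\Pi\|\ll\sqrt{\kappa\eta},\qquad\|F_0\Pi^2\|\ll1.
\end{equation}

\subsection*{Step 3: The complement of the critical range}

We claim that
\begin{equation}\label{eq:outside}
 \E[(F^2-F_2^2)\Pi]=o(1),\qquad\E[(F^2-F_2^2)\ov\Pi]=2\kappa+o(1).
\end{equation}
We have
\[
 F^2-F_2^2=\zeta^2(M^2-\Mt^2)+D_{\om_0-\om_2}D_{\om_0+\om_2}\Mt^2.
\]
Decompose both terms into products $D_1D_2B$, as in Section \ref{sec:second}. The coefficients of $F_2$ vanish up to $T^{1/2}$. So Lemma \ref{lem:first} applies to the sum of the products with $N_1N_2R\leq T^{2-2\kappa}$, and it gives the right-hand sides of \eqref{eq:outside}. Now suppose that $N_1N_2R>T^{2-2\kappa}$.

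In the first term, $M^2-\Mt^2=(M-\Mt)(M+\Mt)$ has length $T^{1-10\kappa}$, and hence $N_1N_2\geq T^{1+8\kappa}$. We use Proposition \ref{prop:off}(i) with $\kappa$ in place of $\ep$. For the twist by $\ov\Pi$ we take $E=\Pi$. For the twist by $\Pi$ we absorb $\Pi$ into $B$ and take $E=1$.

In the second term, $B$ has length $T^{1-2\ep}$ and $N_1N_2\geq T^{1-2\kappa}$. By the choice of $\om_2$, either $N_1\gg T^{1/2+2\eta}$ or $N_1\ll T^{1/2-2\eta}$. In both cases $\max(N_1,N_2)\geq T^{1/2+\eta}$, so Proposition \ref{prop:off}(ii) applies with $E=\Pi$. This proves \eqref{eq:outside}.

\subsection*{Step 4: Restoring the truncation}

Let $Y=\Im\Pi$, so that $Y\Im Z=\frac12\Re(Z\ov\Pi-Z\Pi)$ for any $Z$. Lemma \ref{lem:first} and \eqref{eq:outside} give
\begin{equation}\label{eq:Y}
 \E[Y\Im F]=\tfrac12\kappa+o(1),\qquad\E[Y\Im(F^2-F_2^2)]=\kappa+o(1).
\end{equation}
By the definition of $\beta$,
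\[
 |\beta|\leq\kappa^{-1/2},\qquad|Y-\beta|\leq\kappa^{1/2}|\Pi|^2,\qquad|Y-\beta|\leq\kappa^{3/2}|\Pi|^4.
\]
Hence $|\E[(Y-\beta)F]|\leq\kappa^{3/2}\|\Pi^4\|\,\|F\|\ll\kappa^{3/2}$. Next,
\[
 \beta F^2-Y(F^2-F_2^2)=\beta F_1^2+(\beta-Y)(F_0^2+2F_0F_1)+Y(F_2-F_1)(F_2+F_1).
\]
By \eqref{eq:norms}, the mean of the modulus of the right-hand side is at most
\[
 \kappa^{-1/2}\|F_1\|^2+\kappa^{3/2}\|F_0\Pi^2\|^2+2\kappa^{1/2}\|F_0\Pi^2\|\,\|F_1\|+\|(F_2-F_1)\Pi\|\,\|F_2+F_1\|,
\]
which is $O(\kappa^{3/2}+\kappa\eta)$. Together with \eqref{eq:Y} and $\kappa\leq\eta$, this yields
\[
 \E\bigl[\beta\Im(F-\tfrac14F^2)\bigr]=\tfrac14\kappa+O(\kappa\eta^{1/2}).
\]
Choosing $\eta$ to be a small absolute constant proves \eqref{eq:twisted}.

\section{Proof of Proposition \ref{prop:off}}\label{sec:off}

We first need an estimate for exponential sums with arbitrary coefficients. The mean value theorem gives it without the factor $T^{-\delta_0}$.

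\begin{lemma}\label{lem:comm}
For $0<\eta<1$ there are $\delta_0=\delta_0(\eta)>0$ and $c_1=c_1(\eta)>0$ with the following property. Let $0<N\leq T^{1-\eta}$ and $\xi_n=\sqrt{n/N}$, and let
\[
 S(u)=\sum_na_ne(T\xi_nu),\qquad S^*(u)=\sum_na_n^*e(T\xi_nu),
\]
where $n$ runs over the integers with $\xi_n\in[\frac1{10},2]$. Let $w$ be smooth and supported in $[\frac1{10},2]$. If $T^{-\delta_0}\leq x_0\leq c_1$, then
\begin{equation}\label{eq:comm}
 \int S(u)\ov{S^*(u)}w(u)e(Tx_0u^{-2})\d u\ll_\eta T^{-\delta_0}\|w\|_{C^1}\|a\|_2\|a^*\|_2.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the three norms equal $1$. Set
\[
 k=\lceil2/\eta\rceil\geq3,\qquad\rho=T^{-1/(k+1/2)},\qquad Z=T^{1/2}\rho^{1/4},\qquad\sigma=2N/T,\qquad J=\lfloor\rho/\sigma\rfloor.
\]
Then $T\rho^k=\rho^{-1/2}$. Also $\sigma\leq2\rho^2$, so $J\gg1/\rho$. We define $\delta_0$ by $T^{-\delta_0}=\rho^{1/(k2^{k+2})}$. The $\xi_n$ are $\gg1/T$ apart, so for any coefficients $b_n$
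\begin{equation}\label{eq:ls}
 \int_{\mathcal I}\Bigl|\sum_nb_ne(T\xi_nu)\Bigr|^2\d u\ll\sum_n|b_n|^2
\end{equation}
on every interval $\mathcal I$ of bounded length.

\medskip\noindent\emph{Passage to phase space.}
Fix $g\in C_c^\infty(\R)$ with $\|g\|_2=1$, and fix $\psi\in C_c^\infty(\R)$ equal to $u^{-2}$ on $[\frac1{20},3]$. Define
\[
 \Psi(u,\xi)=w(u)Z^{1/2}\sum_na_ne(T\xi_nu)g(Z(\xi-\xi_n)).
\]
Define $\Psi^*$ in the same way, using $a^*$ and a fixed cutoff equal to $1$ on $[\frac1{10},2]$. By \eqref{eq:ls}, the following bounds hold in $L^2(\R^2)$:
\begin{equation}\label{eq:Psi}
 \|\Psi\|_2+\|\Psi^*\|_2\ll1,\qquad\|(\partial_u-2\pi iT\xi)\Psi\|_2+\|\partial_\xi\Psi\|_2\ll T/Z.
\end{equation}
Consider the two one-parameter unitary groups on $L^2(\R^2)$ given by
\[
 U_xf(u,\xi)=e(-Tx\xi^2/2)f(u+x\xi,\xi),\qquad V_xf(u,\xi)=e(Tx\psi(u))f(u,\xi-x\psi'(u)).
\]
If $x=j\sigma$ with $j\in\Z$, then $Tx\xi_n^2/2=jn$ is an integer. Hence $U_x\Psi$ is obtained from $\Psi$ by replacing $w(u)$ with $w(u+x\xi)$ and multiplying the $n$-th term by $e(-Tx(\xi-\xi_n)^2/2)$. For $|j|\leq J$ this factor is $1+O(T\rho/Z^2)$. So \eqref{eq:ls} gives
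\begin{equation}\label{eq:inv}
 \|U_{j\sigma}\Psi-\Psi\|_2+\|U_{j\sigma}\Psi^*-\Psi^*\|_2\ll\rho^{1/2}\qquad(|j|\leq J).
\end{equation}

Write $g(x)=\int\check g(y)e(-xy)\d y$ and $\Gamma(v)=TZ^{-1/2}\check g(Tv/Z)$. Then
\[
 \Psi(u,\xi)=w(u)\int S(u+v)\Gamma(v)e(-T\xi v)\d v,
\]
and Plancherel's formula in $\xi$ gives
\[
 \langle V_{x_0}\Psi,\Psi^*\rangle=\iint w(u)\,e\bigl(Tx_0(\psi(u)+v\psi'(u))\bigr)\,(S\ov{S^*})(u+v)\,\frac{|\Gamma(v)|^2}T\d u\d v.
\]
Here $|\Gamma|^2/T$ is a probability density that decays rapidly at the scale $Z/T$. The first two factors equal $w(u+v)e(Tx_0\psi(u+v))+O(|v|+Tv^2)$, with no error unless $u$ or $u+v$ lies in $[\frac1{10},2]$. By \eqref{eq:ls}, the integral in \eqref{eq:comm} is therefore $\langle V_{x_0}\Psi,\Psi^*\rangle+O(\rho^{1/2})$.

\medskip\noindent\emph{Differencing.}
Let $\mathbf E_x$ denote the average over $x=(j-j')\sigma$ with $1\leq j,j'\leq J$. Let $W$ be any unitary operator, and let $\Psi^\circ$ be $\Psi$ or $\Psi^*$. Using \eqref{eq:inv}, the Cauchy--Schwarz inequality, and \eqref{eq:inv} again, we get
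\[
 |\langle W\Psi,\Psi^\circ\rangle|^2\ll\Bigl\|\frac1J\sum_{j\leq J}U_{j\sigma}W\Psi\Bigr\|_2^2+\rho\ll\bigl|\mathbf E_x\langle W^{-1}U_xWU_{-x}\Psi,\Psi\rangle\bigr|+\rho^{1/2}.
\]
Put $W_0=V_{x_0}$ and $W_i=W_{i-1}^{-1}U_{x_i}W_{i-1}U_{-x_i}$. Iterating $k$ times gives
\begin{equation}\label{eq:iterated}
 |\langle V_{x_0}\Psi,\Psi^*\rangle|^{2^k}\ll\mathbf E_{x_1}\cdots\mathbf E_{x_{k-1}}\bigl|\mathbf E_{x_k}\langle W_k\Psi,\Psi\rangle\bigr|+\rho^{1/2}.
\end{equation}

\medskip\noindent\emph{The commutator.}
Write $z=(u,\xi)$. Each $W_i$ has the form
\[
 Wf(z)=e(T\vartheta(z))f(z+d(z)),
\]
where $\vartheta$ and $d=(d_1,d_2)$ are smooth in $z,x_0,\dots,x_i$ and do not depend on $T$. To such an operator we attach the function $\Theta=\vartheta+\xi d_1$. The operator $W_k$ is the identity if any of $x_0,\dots,x_k$ is zero. Hence its $\vartheta$ and $d$ are $x_0x_1\cdots x_k$ times smooth functions. In particular
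\[
 \Theta(z)=x_0x_1\cdots x_k\,h(z;x_0,\dots,x_k)
\]
with $h$ smooth.

We compute $h(z;0,\dots,0)$. For $W_0$ we have $\Theta=x_0\psi(u)$. To first order in $x_0$, the functions $\Theta$ add under composition and change sign under inversion. A direct calculation shows that replacing $W$ by $U_xWU_{-x}$ replaces $\Theta(u,\xi)$ by $(\Theta+xd_2^2/2)(u+x\xi,\xi)$, and $d_2^2=O(x_0^2)$. Thus, to first order in $x_0$, passing from $W_{i-1}$ to $W_i$ applies to $\Theta$ the forward difference in $u$ with step $x_i\xi$. It follows that
\[
 h(z;0,\dots,0)=\xi^k\psi^{(k)}(u).
\]
This does not vanish on the rectangle $\Omega=[\frac1{10},2]\times[\frac1{20},3]$, which contains the support of $\Psi$. So, if $c_1$ is small, the function $h_0(z)=h(z;x_0,0,\dots,0)$ satisfies $|h_0|\asymp1$ on $\Omega$.

On $\Omega$, the function $d$ and its first derivatives are $O(\rho^k)$. Hence, for $0\leq r\leq1$, the map $z\mapsto z+rd(z)$ is injective on $\Omega$ and has Jacobian $1+o(1)$. Differentiating $e(-rT\xi d_1)\Psi(z+rd)$ with respect to $r$ and using \eqref{eq:Psi}, we find that
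\[
 \|\Psi(z+d)-e(T\xi d_1)\Psi(z)\|_{L^2(\Omega)}\ll\rho^kT/Z+T\rho^{2k}\ll\rho.
\]
Since $h=h_0+O(\rho)$ and $T\rho^{k+1}=\rho^{1/2}$, we conclude that
\[
 \langle W_k\Psi,\Psi\rangle=\int_\Omega|\Psi(z)|^2e\bigl(Tx_0x_1\cdots x_kh_0(z)\bigr)\d z+O(\rho^{1/2}).
\]

\medskip\noindent\emph{The last average.}
The average over $x_k$ of the exponential above is $|J^{-1}\sum_{j\leq J}e(j\theta/J)|^2$, where $\theta=Tx_0\cdots x_{k-1}J\sigma h_0(z)$. As $\theta\ll\rho^{-1/2}=o(J)$, this average is $O(\theta^{-2})$. For all but a proportion $O(\rho^{1/(4k)})$ of the tuples $(x_1,\dots,x_{k-1})$, we have $|x_i|\geq\rho^{1+1/(4k)}$ for each $i$. For these tuples $|\theta|\gg x_0\rho^{-1/4}\geq\rho^{-1/8}$. So the right-hand side of \eqref{eq:iterated} is $O(\rho^{1/(4k)})$, and \eqref{eq:comm} follows.
\end{proof}

We turn to Proposition \ref{prop:off}. Write $D_i=\sum_nw_i(n/N_i)n^{-s}$ and $E=\sum_ke_kk^{-s}$. If some $N_i$ exceeds $T$, the dual sum in Lemma \ref{lem:flip} is empty, and $f\les T^{-4/5+1/5+1/2+1/20}$. So we assume that $N_1\leq N_2\leq T$. We let $0<\ep_1\leq\min(\ep,\frac14)$ be a small constant, chosen below.

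\subsection*{Step 1: Removing \texorpdfstring{$B$}{B}}

Let $H=D_1D_2E$ or $H=D_1D_2\ov E$, so that $f=HB$, and put
\[
 \Delta(v)=\frac1T\int\p(t/T)H(t)e^{-itv}\d t.
\]
By Lemma \ref{lem:flip}, up to $O(T^{-4/5})$, we may regard $|D_i|$ as the modulus of a Dirichlet polynomial of length $O(\min(N_i,T/N_i))$. The dependence of its coefficients on $t$ is removed by Mellin inversion. The product of these two lengths with $K$ is $O(T)$ in case (i), and also in case (ii) if $\kappa_0\leq\eta$. The mean value theorem and Plancherel's formula then give
\begin{equation}\label{eq:L2}
 T\int_\R|\Delta(v)|^2\d v\les1.
\end{equation}

If $B=\sum b_mm^{-s}$, then $I_f(\la)=\sum_mb_mm^{-1/2}\Delta(\log m-\la)$. Let $R=T^{1-\ep_1}$. Split the sum into dyadic intervals. Multiplying $m$ by a suitable positive integer moves each of these into $[R,4R]$, at the cost of a change in $\la$. By the Cauchy--Schwarz inequality,
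\[
 |I_f(\la)|^2\les\sup_{\mu\in\R}\sum_{R\leq m\leq4R}|\Delta(\log(m/R)-\mu)|^2.
\]
Since $\Delta$ is the Fourier transform of a function supported in $[T,2T]$, we have
\[
 |\Delta(\log(m/R)-\mu)|^2\ll T\int_0^\infty|\Delta(\log y-\mu)|^2\bigl(1+T|\log(Ry/m)|\bigr)^{-A}\,\frac{\mathrm dy}y.
\]
The sum of the last factor over $m$ is $O(1)$. It is $O(1/T)$ unless $Ry$ lies within $T^{-2\ep_1/3}$ of an integer in $[R,4R]$. So this sum is
\[
 \ll\frac1T+w(y)\Bigl|\frac1J\sum_{j\leq J}e(jRy)\Bigr|^2,\qquad J=\lfloor T^{\ep_1/2}\rfloor,
\]
where $w\geq0$ is smooth, supported in $[\frac12,5]$, and equal to $1$ on $[\frac23,\frac92]$. Expanding the square and using \eqref{eq:L2} for the diagonal terms, we obtain
\begin{equation}\label{eq:reduction}
 |I_f(\la)|^2\les T^{-\ep_1/2}+\sup|\mathcal C|,\qquad\mathcal C=T\int|\Delta(\log y-\mu)|^2w(y)e(Xy)\d y.
\end{equation}
The supremum is over $\mu\in\R$ and $T^{1-\ep_1}\leq X\leq T^{1-\ep_1/2}$. It remains to save a power of $T$ in $\mathcal C$.

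\subsection*{Step 2: Case (i)}

Applying Lemma \ref{lem:flip} to both blocks gives
\[
 H(t)=\chi(t)^2\sum_{n_1,n_2,k}w_1\Bigl(\frac t{2\pi n_1N_1}\Bigr)w_2\Bigl(\frac t{2\pi n_2N_2}\Bigr)\frac{\ov{e_k}}{(n_1n_2k)^{\bar s}}+O(T^{-11/20+o(1)}).
\]
Here $n=n_1n_2k\ll KT^2/(N_1N_2)\leq T^{1-\ep}$. In $\Delta(\log y-\mu)$, the phase of such a term is $t\log(ne^\mu/y)-2t\log(t/2\pi e)$. It is stationary at $t_0=2\pi\sqrt{ne^\mu/y}$, where it has value $2t_0$ and second derivative $-2/t_0$. We apply stationary phase, with error $O(T^{-1/2})$ in each integral over $t$. With $N=T^2e^{-\mu}/4$, this gives for $\frac14\leq y\leq6$
\begin{equation}\label{eq:voronoi}
 \Delta(\log y-\mu)=T^{-1/2}\sum_nA_n(y)\,e\bigl(T\sqrt{n/N}\,y^{-1/2}\bigr)+O(T^{-11/20+o(1)}).
\end{equation}
The amplitudes satisfy $A_n^{(j)}(y)\les n^{-1/2}$, and they vanish unless $\sqrt{n/N}\in[\frac1{10},2]$. In particular, the sum is empty unless $N\leq T^{1-\ep/2}$.

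By \eqref{eq:L2}, the error term in \eqref{eq:voronoi} contributes $\les T^{-1/20}$ to $\mathcal C$. After multiplying by a smooth cutoff, we may write $A_n(y)=\sum_{l\in\Z}a_{n,l}\,e(ly/6)$ on the support of $w$, with $\sum_n|a_{n,l}|^2\les(1+|l|)^{-10}$. We substitute $u=y^{-1/2}$ and apply Lemma \ref{lem:comm} with $x_0=X/T$ to each pair of indices $l,l'$. If $\ep_1\leq\delta_0(\ep/2)$, the result is
\[
 \mathcal C\les T^{-\delta_0(\ep/2)}+T^{-1/20}.
\]
This proves (i).

\subsection*{Step 3: Case (ii)}

Let $\Delta_0$ be the function $\Delta$ that corresponds to $E=1$. Then $\Delta(v)=\sum_ke_kk^{-1/2}\Delta_0(v+\log k)$ if $H=D_1D_2E$. In the other case the same holds with $\ov{e_k}$ and $v-\log k$. Allowing a change in $\mu$, in both cases we have $\sup|\mathcal C|\les K\sup|\mathcal C_{k,k'}|$, where $k,k'\leq K$ and
\[
 \mathcal C_{k,k'}=T\int\Delta_0(\log ky-\mu)\,\ov{\Delta_0(\log k'y-\mu)}\,w(y)e(Xy)\d y.
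\]
Put
\[
 \eta_2=\eta\,2^{-3-1/\eta},\qquad\eta_1=\eta_2/6,\qquad\kappa_0=\min\bigl(\eta_1/3,\ \delta_0(\eta_1/2)/2,\ 1/40\bigr),
\]
and take $\ep_1\leq\delta_0(\eta_1/2)$.

\subsection*{The case \texorpdfstring{$N_1N_2\geq T^{1+\eta_1}$}{of long blocks}}

Apply \eqref{eq:voronoi} to each factor $\Delta_0$. Their frequencies are $\sqrt{nk'/N}$ and $\sqrt{nk/N}$, where now $N=kk'T^2e^{-\mu}/4$. If the sums are nonempty, then $N\ll KT^{1-\eta_1}$, so that $N\leq T^{1-\eta_1/2}$. The argument of Step 2 gives
\[
 \mathcal C_{k,k'}\les T^{-\delta_0(\eta_1/2)}+T^{-1/20}.
\]
By the choice of $\kappa_0$, a power saving remains after multiplication by $K$.

\subsection*{The case \texorpdfstring{$N_1N_2<T^{1+\eta_1}$}{of unbalanced blocks}}

Now $N_2/N_1\geq T^{2\eta-\eta_1}$. With $\Phi(x)=\int\p(t)e^{-ixt}\d t$, we have
\[
 \Delta_0(v)=\sum_{n_1,n_2}\frac{w_1(n_1/N_1)w_2(n_2/N_2)}{\sqrt{n_1n_2}}\,\Phi\bigl(T(v+\log n_1n_2)\bigr).
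\]
Expand both factors of $\mathcal C_{k,k'}$, using variables $n_1,n_2$ and $n_1',n_2'$. Substitute $y=e^{\mu+x/T}/(kn_1n_2)$, and put $l=k'n_1'n_2'-kn_1n_2$. Omitting the arguments of the $w_i$, we get
\[
 \mathcal C_{k,k'}=\int\Phi(x)\sum_{n_1,n_2,n_1',n_2'}\frac{w_1w_2\,\ov{w_1w_2}}{\sqrt{n_1n_2n_1'n_2'}}\,\ov{\Phi\Bigl(x+T\log\Bigl(1+\frac l{kn_1n_2}\Bigr)\Bigr)}\,yw(y)\,e(Xy)\d x.
\]
By the decay of $\Phi$, we may restrict to $|x|\leq T^{\eta_1}$ and $|l|\leq KT^{3\eta_1}$.

Fix $x,l,n_1,n_1'$. Then $n_2$ determines $n_2'$ and runs over at most one residue class modulo $g=k'n_1'/(kn_1,k'n_1')$. This class has $O(Y)$ relevant terms, where $Y=N_2/g$ satisfies $T^\eta\leq Y\leq T$. The coefficient of $e(Xy)$ is a product of functions of bounded variation, each evaluated at a monotone function of $n_2$. Its supremum and total variation are $O(1/(N_1N_2))$.

As a function of the index of $n_2$ in its class, the phase $Xy$ has $j$-th derivative of size $\la_j=XY^{-j}$. Since $Y^{1/2}\leq X\leq T$, there is an integer $2\leq j\leq2+1/\eta$ with $Y^{-3/2}\leq\la_j\leq Y^{-1/2}$. Van der Corput's derivative tests \cite[Theorems 5.9, 5.11 and 5.13]{Ti} bound every partial sum of $e(Xy)$ by
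\[
 \ll Y\la_j^{1/(2^j-2)}+Y^{1-2^{2-j}}\la_j^{-1/(2^j-2)}\ll Y^{1-2^{-j-1}}\leq YT^{-\eta_2}.
\]
We have $1/g\leq K(n_1,n_1')/n_1'$. So partial summation gives
\[
 \mathcal C_{k,k'}\ll\frac{KT^{3\eta_1}}{N_1N_2}\,T^{-\eta_2}\sum_{n_1,n_1'\asymp N_1}\frac{KN_2\,(n_1,n_1')}{n_1'}\les K^2T^{-\eta_2/2}.
\]
Hence $\mathcal C\les K^3T^{-\eta_2/2}\leq T^{-\eta_2/4}$. In view of \eqref{eq:reduction}, this proves (ii), with $\kappa_0$ depending only on $\eta$. \qed

\end{document}
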